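\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\reals}{\mathbb{R}}

\begin{document}

\title{Sorting and Delaunay Triangulations in $O(N\sqrt{\log N})$ Time with Restricted Floor and Unbounded Spread}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $N$ arbitrary real numbers can be sorted in $O(N\sqrt{\log N})$ expected time on a real-RAM whose floor function is restricted to results of $O(\log N)$ bits. As a consequence, the Delaunay triangulation of $N$ points in the plane can be constructed within the same bound, whatever their spread. Earlier $o(N\log N)$ algorithms in this model need an assumption on the input, such as bounded spread. Our algorithm carries out many binary searches at once by rounding random linear combinations of the input numbers.
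\end{abstract}

Buchin~\cite{b08}, building on work of Chan~\cite{c08}, constructed the Delaunay triangulation of $N$ points in the plane in linear expected time under two assumptions. The first is that the real-RAM has a \emph{restricted} floor function, available only when the result has $O(\log N)$ bits. The second is that the spread, the ratio of the largest to the smallest distance, is polynomial in $N$. Chan and P{\v a}tra{\c s}cu~\cite{cp09} had obtained $o(N\log N)$ time for coordinates that fit into machine words. For such coordinates Buchin and Mulzer~\cite{bm11} reduced the problem to integer sorting, and L\"offler and Mulzer~\cite{lm12} made the reduction deterministic. For arbitrary real coordinates, van der Hoog et al.~\cite{hrsw26} recently gave an $O(N\sqrt{\log N})$ algorithm for points already sorted along both axes. The remaining obstacle is therefore the sorting of real numbers, which takes $\Omega(N\log N)$ time without a floor function. Han~\cite{h20} sorts reals in $O(N\sqrt{\log N})$ time, but he rounds to integers of unbounded length. A real-RAM that can do this solves NP-hard problems in polynomial time~\cite{s79}, whereas a restricted floor can be simulated by $O(\log N)$ comparisons. To our knowledge, no bound better than $O(N\log N)$ was known with the restricted floor.

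Here we keep the model of Chan and Buchin and drop the assumption on the input. We sort arbitrary reals in $O(N\sqrt{\log N})$ expected time (Theorem~\ref{thm:sort}), and obtain the same bound for Delaunay triangulations (Corollary~\ref{cor:dt}). We do not reach linear time. The algorithm uses unit-cost arithmetic on linear forms in the input with coefficients of $N^{o(1)}$ bits. Long coefficients are not needed to break the $N\log N$ barrier, however: with coefficients of $O(\log N)$ bits the same algorithm sorts in $O(N\log N/\log\log N)$ expected time. Throughout, the operations $+,-,\times,/$, comparisons and the restricted floor take constant time. Integers of $O(\log N)$ bits can be used as addresses and drawn at random in constant time.

Suppose that the input is a balanced binary hierarchy of clusters with enormous ratios between successive scales. Rounding the offset of a number from its current cluster then reveals only its next branch. We round sums of such offsets instead. In a search among $2^t$ splitters, an offset is usually very close to a difference of two splitters, and this difference has a name of $O(t)$ bits. The leading $O(t^2)$ bits of a random linear combination identify about $t$ offsets at once. A table supplies the real number that cancels them, and subtracting it uncovers the next scale, however small. With $t=\Theta(\sqrt{\log N})$, the $t$ comparisons of a search thus cost constant amortized time. We borrow several ideas: sparse recovery from random linear sketches (see~\cite{gi10}), the peeling process of invertible Bloom lookup tables~\cite{gm11}, table lookup on $\sqrt{\log N}$ records of $\sqrt{\log N}$ bits as in~\cite{cp10}, and the packing of many integers into one real number (see~\cite{cwx22}).

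\begin{figure}[t]
\hrule\smallskip
\noindent\textbf{Algorithm 1:} Locating a Batch using Sketches
\smallskip\hrule\smallskip
\noindent\textbf{Input:} Points $x_1,\dots,x_M\in\reals$ and the tables for a fixed search tree\\
\textbf{Output:} The leaf of the search tree reached by each point
\begin{itemize}\setlength{\itemsep}{0pt}
\item[\textbf{1}] In each of two copies, put all points at the root and compute the sketch of every group.
\item[\textbf{2}] For each phase $\ell=1,\dots,L$:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[\textbf{2.1}] In each copy, find and retire all points with $|z_j|>\sigma_\ell$.
\item[\textbf{2.2}] In each copy, add up the sketches of the groups in every bin. Set all clocks to $0$ and wake all bins.
\item[\textbf{2.3}] While some bin is awake, let all awake bins attempt a step. Then retire the points that reached a leaf and wake their bins in both copies. (A bin with clock $2Z$ is never awake.)
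\item[\textbf{2.4}] In each copy, apply the logged moves to the sketches of the groups.
\end{itemize}
\item[\textbf{3}] Locate the remaining points by table lookup.
\end{itemize}
\hrule
\end{figure}

\paragraph{General Setup.}
We will reduce sorting to the following location problem. We are given sorted \emph{splitters} $y_1\le\dots\le y_{K-1}$, where $K=2^t$, and $m\ge 2^{Ct^2}$ real \emph{points}, where $C$ is a sufficiently large constant. The splitters are stored in the inner nodes of a complete binary search tree, with $y_s$ at node $s$, and a point $x$ goes left at $s$ if $x\le y_s$. We want to find the leaf of every point in $O(m)$ total time. We may assume that $t$ exceeds any given constant, since otherwise binary search suffices. The $t$ numbers $|x-y_s|$, for $s$ on the search path of $x$, are the \emph{distances} of $x$. All norms are maximum norms. We set
\begin{gather*}
g=K^5,\qquad Z=K^{10},\qquad D=K^{24},\qquad M=K^{50},\qquad k=440,\qquad P=660t,\\
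\eta=K^{-55P},\qquad \Gamma=k!\,M\eta^{-k},\qquad \Lambda=20M\Gamma .
\end{gather*}
Thus $\Lambda$ is an integer of $O(t^2)$ bits.

We permute the points at random and cut them into \emph{batches} of $M$ points. The fewer than $M$ points left over are located by binary search. A batch $x_1,\dots,x_M$ is cut into \emph{blocks} of $D$ points, and a block into \emph{groups} of $g$ points. Each batch is handled by Algorithm~1. All further random choices are independent, are made once, and are shared by all batches.

Every index $j\le M$ gets a uniformly random \emph{shift} $u_j\in\{0,\dots,Z-1\}$. The \emph{shifted distances} of $x_j$ are its distances multiplied by $\Lambda^{-u_j}$. During the search, $x_j$ has a \emph{state} $s_j$, which is an inner node on its search path, and a \emph{residual}
\[
z_j=\Lambda^{-u_j}(x_j-y_{s_j}).
\]
A \emph{move} $(j,s,s')$ changes the state of $x_j$ from $s$ to a proper descendant $s'$. When the leaf of $x_j$ is known we \emph{retire} the point, and from then on $z_j=0$. We keep two \emph{copies} of all states and residuals. A move affects one copy, while a point is always retired in both.

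We decrease the residuals in \emph{phases}. Consider the positive numbers $\Lambda^{-u}|y-y'|$, where $y,y'$ are splitters and $u\in\{0,\dots,Z-1\}$. We cover them by disjoint intervals $(\sigma_\ell\Lambda^{-Z},\sigma_\ell]$, $\ell=1,\dots,L$, each time taking for $\sigma_\ell$ the largest number not yet covered. This covers all remaining numbers of the pair $y,y'$ that defines $\sigma_\ell$, so $L\le K^2$. Let $\sigma_0=\infty$ and $\sigma_{L+1}=0$.

Phases can differ greatly in the amount of work, so we estimate it by sampling. A distance \emph{belongs} to phase $\ell$ if it lies in $(\sigma_\ell\Lambda^{-2Z-1},\sigma_\ell\Lambda^{Z-1}]$. Since $\sigma_{\ell+1}\le\sigma_\ell\Lambda^{-Z}$, a distance belongs to at most three phases. The \emph{weight} of a point in phase $\ell$ is the fraction of its $t$ distances that belong to the phase, plus $1$ if its smallest distance does. It is at most $2$, and its sum over all phases is at most $6$. Let $h_\ell$ be the total weight of the first group of the first batch, rounded up, plus $2K^3$. Let $R_\ell=4Dh_\ell/(gZ)$. Then
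\begin{equation}\label{eq:sum}
\sum_\ell h_\ell\le 9g,\qquad \sum_\ell 2R_\ell\cdot 2Z\le 144D,\qquad R_\ell\ge K^{12}.
\end{equation}
In phase $\ell$ every block has $R_\ell$ \emph{bins} in each copy. Every group is assigned to a uniformly random bin of its block in each copy, so it lies in two bins. Every group also has $h_\ell$ \emph{slots}, and every pair $(j,s)$ of an index and a node is assigned to a uniformly random slot of the group of $x_j$.

\paragraph{Sketches.}
Let $A$ be a $k\times M$ matrix with independent entries, uniform in $\{\eta,2\eta,\dots,1\}$, and let $a_j$ be its $j$th column. The residual vector $z\in\reals^M$ of a group or bin consists of the residuals of its points and is zero elsewhere. Its \emph{sketch} is $Az\in\reals^k$. We store only the sketches, not the residuals.

\begin{lemma}\label{lem:sketch}
Let $\mathcal F\subset\reals^M$ be a set of at most $K^{54P}$ vectors that does not depend on $A$. With probability at least $1-1/K$,
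\begin{equation}\label{eq:sketch}
\|f+\zeta\|\le\Gamma\,\|A(f+\zeta)\|
\end{equation}
for all $f\in\mathcal F$ and all $\zeta\in\reals^M$ with fewer than $k$ nonzero entries.
\end{lemma}

\begin{proof}
Fix $f$ and a set $I$ of $k-1$ indices. Obtain $f'$ from $f$ by zeroing the entries in $I$ and scaling so that $f'_i=\|f'\|=1$ for some $i\notin I$. If $f$ vanishes outside $I$, let $f'$ be a unit vector $\mathbf e_i$ with $i\notin I$. For $\zeta$ supported on $I$ we can write $f+\zeta=\sum_{j\in I}\lambda_j\mathbf e_j+\lambda_i f'$. Then $\|f+\zeta\|=\|\lambda\|$ and $A(f+\zeta)=G\lambda$, where the $k\times k$ matrix $G$ has the columns $a_j$, $j\in I$, followed by $Af'$.

Condition on all of $A$ except the $k-1$ entries that lie on the diagonal of $G$ and the last entry of $a_i$. The diagonal entries of $G$ are now independent, each uniform on $1/\eta$ values with spacing $\eta$, and the other entries are fixed. The leading principal minors of $G$ satisfy $\Delta_0=1$ and $\Delta_r=G_{rr}\Delta_{r-1}+c_r$, where $c_r$ depends only on earlier diagonal entries. Hence $|\Delta_r|<\eta|\Delta_{r-1}|$ has probability at most $2\eta$. So $|\det G|\ge\eta^k$ except with probability $2k\eta$. The entries of $G$ have absolute value at most $M$ in the last column and at most $1$ elsewhere, and Cramer's rule then gives $\|\lambda\|\le\Gamma\|G\lambda\|$. Over all $f$ and $I$ the failure probability is at most $2k\eta K^{54P}M^k\le 1/K$.
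\end{proof}

\paragraph{Packets.}
We cannot afford constant time per move, so we handle moves and states in bulk. A \emph{record} is a tuple of at most three integers from $\{0,\dots,M\}$. A \emph{packet} is a set of at most $6P$ records, stored in sorted order as one integer of $O(t^2)$ bits. Any function of $O(t^2)$ bits that can be evaluated in $2^{O(t^2)}$ time from the splitters and the shared random choices can be tabulated in advance, even if its values are real. We use a constant number of such tables. For $C$ large enough, all preprocessing takes $O(m)$ time.

\begin{lemma}\label{lem:pack}
The states of a batch can be initialized in $O(M)$ time and stored so that the following operations are supported.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] Given $q$ disjoint packets and a tabulated map that sends their records to $n=O(M)$ destinations, at most $P$ to each, compute the packet of every destination in $O(q+n)$ time.
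\item[(b)] Execute a packet of moves from one block in $O(1)$ time.
\item[(c)] Given $q=O(M)$ disjoint \emph{requests}, each a packet of at most $P$ indices from one block, return for each the packet of pairs $(j,s_j)$, in $O(q+D)$ total time.
\end{enumerate}
Any fixed sequence of $O(M)$ operations is performed correctly with probability $1-O(1/K)$.
\end{lemma}

Here and below we use the following Chernoff bounds~\cite{mu05}. A sum of independent indicators with mean at most $\mu$ reaches $2\mu$ with probability at most $e^{-\mu/3}$, and reaches $a\ge 6\mu$ with probability at most $2^{-a}$.

\begin{proof}
For every record $r$ choose random $\alpha(r),\beta(r)\in\{1,\dots,H\}$. The \emph{code} of a set of at most $6P$ pairs $(r,r')$ of records is $\sum\alpha(r)\beta(r')$. The codes of two distinct sets differ by a nonzero polynomial of degree two in the $\alpha$'s and $\beta$'s, so they agree with probability at most $2/H$~\cite{s80}. For a suitable $H=2^{O(t^2)}$ all codes are distinct with probability at least $1-1/K$, and a table inverts them. Let $B=2^{O(t^2)}$ be an integer larger than $6PH^2$ and $M$.

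For (a), look up $\sum_r\alpha(r)\beta(0)B^{-d(r)}$ for each packet, where $d(r)\in\{1,\dots,n\}$ is the destination of $r$, and add these reals. The first $n$ fractional digits of the sum in base $B$ encode the desired packets. Each digit is extracted by a multiplication, a restricted floor and a subtraction.

For (b) and (c), choose distinct primes $p_1,\dots,p_D$ between $B$ and $2B$. Precompute integers $0\le\chi_i<p_1\cdots p_D$, stored as reals, with $\chi_i\equiv1$ modulo $p_i$ and $\chi_i\equiv0$ modulo the other primes. Map the indices of each block bijectively to the \emph{columns} $1,\dots,D$ by an independent random cyclic rotation, and let $c(j)$ be the column of $j$. For each block we store the integer
\[
X=\sum_{j\text{ in the block}}\alpha(j,s_j)\,\chi_{c(j)} .
\]
A packet of moves changes $X$ by a tabulated amount, which gives (b).

We answer the requests in bundles of at most $D$, in $O(D)$ time per bundle. For the $r$th request of a bundle, look up $\beta(r)\sum_j\chi_{c(j)}$, summed over its indices, and multiply this by the integer $X$ of its block. Let $W$ be the sum of these products. Then
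\[
W\equiv\sum\alpha(j,s_j)\beta(r)\pmod{p_i},
\]
where the sum is over the indices $j$ in column $i$ requested in the bundle, and $r$ is the number of the request for $j$. Each block contributes at most one term, independently of the other blocks, and the expected number of terms is at most $P$. Except with probability $2^{-6P}$, the residue is therefore the code of a set of at most $6P$ pairs. This probability is small enough for a union bound over all columns, bundles and operations.

It remains to find all $D$ residues in $O(D)$ time. We have $W<B^{3D}$, so we can extract the digits of $W=\sum_{l<3D}W_lB^l$, starting with the most significant one. Using the precomputed reals $Y_l=\sum_{i=1}^D(B^l\bmod p_i)B^{-3i}$ we form $\sum_lW_lY_l$. The $i$th fractional digit of this number in base $B^3$ is $\sum_lW_l(B^l\bmod p_i)$, because this value is less than $6DB^2\le B^3$. It is congruent to $W$ modulo $p_i$. We extract these digits, reduce and decode them, and send the records $(j,s_j,r)$ to their requests by (a).
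\end{proof}

\paragraph{Point Location in a Phase.}
In Step~2.3 every bin has a \emph{clock} $\tau\in\{0,\dots,2Z\}$ and a \emph{threshold} $\theta=\sigma_\ell\Lambda^{-\tau}$. We call the iterations of Step~2.3 \emph{rounds}. Between rounds, the residual vector $z$ of every bin will satisfy the invariant
\begin{equation}\label{eq:inv}
\|z\|\le\theta .
\end{equation}
To attempt a step, a bin computes $F=\Lambda^{-2}\lfloor\Lambda^2Az/\theta\rfloor$ from its sketch, using $k$ floors with results of $O(t^2)$ bits. A \emph{candidate} is a vector $v=w+\zeta\in\reals^M$ such that
\begin{itemize}\setlength{\itemsep}{0pt}
\item $w$ has at most $P$ nonzero entries, each of the form $w_j=\Lambda^{-u_j}(y-y')/\theta$ for splitters $y,y'$, and
\item $\zeta$ has fewer than $k$ nonzero entries, each a multiple of $\Lambda^{-2}$ in $[-1,1]$.
\end{itemize}
It \emph{fits} if $\|Av-F\|\le2M\Lambda^{-2}$. There are $2^{O(t^2)}$ candidates, so a table indexed by $(\ell,\tau,F)$ can specify a fitting one. If there is none, the bin falls asleep. Otherwise, as we will show, the candidate satisfies
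\begin{equation}\label{eq:acc}
\|v-z/\theta\|\le 1/(4\Lambda).
\end{equation}

The bin requests the states of $J=\{j:|v_j|>1/(2\Lambda)\}$. The requests of all bins of a copy are answered together by Lemma~\ref{lem:pack}(c). For $j\in J$ let
\[
\tilde x_j=y_{s_j}+\Lambda^{u_j}\theta v_j,\qquad \rho_j=\Lambda^{u_j-1}\theta .
\]
By~\eqref{eq:acc} we have $|\tilde x_j-x_j|\le\rho_j/4$. We search for $\tilde x_j$ from $s_j$ downwards until we reach a leaf or a node $s'$ with $|\tilde x_j-y_{s'}|\le\rho_j/2$. Every branch taken is also correct for $x_j$. In the first case we mark $x_j$ for retirement. In the second case we make the move $(j,s_j,s')$, after which $|z_j|\le3\theta/(4\Lambda)$. The same bound holds for all $j\notin J$. The bin advances its clock by one, and~\eqref{eq:inv} holds again once the marked points are retired.

None of these searches is performed at run time. The packet $J$ is a function of $(\ell,\tau,F)$. Together with the returned states, these data determine the marked points and their leaves, the packet of moves, and the vector
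\begin{equation}\label{eq:delta}
\sum_{\text{moves }(j,s,s')}\Lambda^{-u_j}(y_{s'}-y_s)\,a_j .
\end{equation}
We look these up, subtract~\eqref{eq:delta} from the sketch of the bin, execute the moves by Lemma~\ref{lem:pack}(b), and append their packet to a log.

At the end of the round we list the marked points without repetitions and retire them. In each copy we read their states by Lemma~\ref{lem:pack}(c), with one request per point. We then compute $z_j$ from $x_j$ and subtract $z_ja_j$ from the sketches of the group and the bin of $x_j$. In this way progress in one copy can free a sleeping bin in the other.

The sketches of the groups are not corrected for the moves until Step~2.4. There we send every logged move $(j,s,s')$ to the slot of $(j,s)$ by Lemma~\ref{lem:pack}(a). For each slot we look up the vector~\eqref{eq:delta} of its packet and subtract it from the sketch of its group.

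\paragraph{Point Location between Phases.}
We will show that after phase $\ell-1$ all residuals have absolute value at most $\sigma_{\ell-1}\Lambda^{-Z}$. Suppose that $\sigma_\ell<|z_j|\le\sigma_{\ell-1}\Lambda^{-Z}$. By the choice of the phases, no number $\Lambda^{-u_j}|y-y_{s_j}|$ with $y$ a splitter lies in this range. If this number is below the range, $x_j-y$ has the sign of $z_j$. If it is above, $x_j-y$ has the sign of $y_{s_j}-y$. Hence the leaf of $x_j$ can be looked up from $j$, $s_j$, $\ell$ and the sign of $z_j$. The leaf is also known if $z_j=0$. With $\ell=L+1$ this implements Step~3.

Step~2.1 has to find the points with $|z_j|>\sigma_\ell$ without inspecting the others. Consider a group with residual vector $z$. If $Az=0$, the group is done. Otherwise we compute $F$ as above, but with $\theta=2\Gamma\|Az\|$, and look up a fitting candidate $v$ with $w=0$ and at most $11$ nonzero entries. We will show that $v$ exists and that its support contains an index $j$ with $|z_j|=\|z\|$. We request the states of the unretired points of the group in this support, compute their residuals, and retire those with $|z_j|>\sigma_\ell$. If there is no such point, the group is done; otherwise we repeat. All groups of a copy do this together, in at most $g+1$ rounds.

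\paragraph{Analysis.}
Fix a batch. For a phase $\ell$ and $0\le\tau<2Z$ let $\theta=\sigma_\ell\Lambda^{-\tau}$. A point is \emph{busy} at $(\ell,\tau)$ if one of its shifted distances lies in $(\theta\Lambda^{-2},\theta]$, and \emph{critical} if its smallest shifted distance does. These notions do not depend on the run of the algorithm. The critical points are those whose residuals may be far from all shifted differences of splitters.

\begin{lemma}\label{lem:good}
With probability $1-O(1/K)$ the following hold for all $(\ell,\tau)$.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] For every $a>0$, each group has at most $11$ points with a shifted distance in $(a\Lambda^{-2},a]$.
\item[(ii)] Each bin has at most $P$ busy points.
\item[(iii)] For every set of $q\ge1$ of the $2R_\ell$ bins of a block, fewer than $5q$ groups contain a critical point and have both their bins in the set.
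\item[(iv)] Each slot is assigned at most $P$ pairs $(j,s)$ for which $s$ is on the search path of $x_j$ and $|x_j-y_s|$ belongs to phase $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every group is a uniformly random set of $g$ of the $m$ points. By Hoeffding's inequality for sampling without replacement~\cite{h63}, its weight in a phase differs from the mean by more than $K^3$ with probability at most $2e^{-K/2}$. We apply this to the groups of our batch and to the group that defines $h_\ell$. We may then fix the permutation and assume that every group of the batch has weight at most $h_\ell$ in every phase $\ell$.

For (i), choose $12$ points of a group and a positive distance of each. Given the shift of the first point, each of the others has at most four shifts that make the ratio of its shifted distance to that of the first lie in $(\Lambda^{-2},\Lambda^2)$. So (i) fails with probability at most
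\[
(M/g)(gt)^{12}(4/Z)^{11}=O(t^{12}K^{-5}).
\]

A distance is shifted into $(\theta\Lambda^{-2},\theta]$ with probability at most $2/Z$, and only if it belongs to phase $\ell$. Write $R=R_\ell$. A block has weight at most $Dh_\ell/g=RZ/4$. It therefore has in expectation at most $R/2$ critical and at most $tR/2$ busy points. Since the shifts are independent, it has at most $R$ critical and $tR$ busy points except with probability $2e^{-R/6}$. We fix the shifts and assume this for all blocks and all $(\ell,\tau)$.

The number of groups with a busy point in a given bin is binomial with mean at most $t$. It reaches $60t$ with probability at most $K^{-60}$. By~\eqref{eq:sum} there are at most $144M$ choices of a phase, a bin and $\tau$. With (i) this gives (ii), as $P=11\cdot60t$. Similarly, a group has at most $th_\ell$ pairs as in (iv), spread over $h_\ell$ slots. There are at most $9M$ slots over all phases, and each overflows with probability at most $2^{-P}$.

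At most $R$ groups of a block contain a critical point. So (iii) fails for a given block and given $(\ell,\tau)$ with probability at most
\[
\sum_{1\le q\le R/5}\binom{2R}{q}\binom{R}{5q}\Big(\frac qR\Big)^{10q}
\le\sum_{1\le q\le R/5}\Big(2e\Big(\frac e5\Big)^5\Big(\frac qR\Big)^4\Big)^q=O(R^{-4})=O(K^{-48}).
\]
There are at most $(M/D)\cdot L\cdot2Z\le2K^{38}$ such choices.
\end{proof}

From now on assume (i)--(iv). For a bin at $(\ell,\tau)$, let $z^\circ$ be $z/\theta$ with the entries of the points that are not busy replaced by zero. A busy point is retired or in one of $t$ states. By (ii), $z^\circ$ is therefore one of at most $(t+1)^P$ vectors, and the list of these vectors does not depend on $A$. Let $\mathcal F$ consist of $0$ and all differences $z^\circ-w$, over all bins, all $(\ell,\tau)$, all $z^\circ$ in the list, and all $w$ allowed in a candidate at $(\ell,\tau)$. Then
\[
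|\mathcal F|\le1+144M(t+1)^P(MK^2+1)^P\le K^{54P},
\]
so by Lemma~\ref{lem:sketch} we may also assume~\eqref{eq:sketch}.

\begin{lemma}\label{lem:dec}
Under these assumptions the following hold.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] If a bin satisfies~\eqref{eq:inv} and has fewer than $k$ unretired critical points, some candidate fits.
\item[(b)] If a bin satisfies~\eqref{eq:inv}, every fitting candidate satisfies~\eqref{eq:acc}.
\item[(c)] If a group has $z\ne0$ in Step~2.1, then $Az\neq0$, the lookup succeeds, and the support of its result contains every $j$ with $|z_j|=\|z\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $A$ increases norms by a factor of at most $M$, and $\|F-Az/\theta\|\le\Lambda^{-2}$. Hence any candidate within $\Lambda^{-2}$ of $z/\theta$ fits.

(a) Let $x_j$ be an unretired point of the bin, so that $|z_j|\le\theta$ is one of its shifted distances. If $x_j$ is not busy, then $|z_j|\le\theta\Lambda^{-2}$ and we take $v_j=0$. If it is busy but not critical, some splitter $y$ has $\Lambda^{-u_j}|x_j-y|\le\theta\Lambda^{-2}$, and we take $w_j=\Lambda^{-u_j}(y-y_{s_j})/\theta$. If it is critical, we round $z_j/\theta$ to obtain $\zeta_j$. By (ii) this defines a candidate, and it is within $\Lambda^{-2}$ of $z/\theta$.

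(b) We have $\|z^\circ-z/\theta\|\le\Lambda^{-2}$. If $v=w+\zeta$ fits, then $\|A(z^\circ-v)\|\le4M\Lambda^{-2}$. Applying~\eqref{eq:sketch} to $(z^\circ-w)-\zeta$ gives
\[
\|v-z/\theta\|\le(4M\Gamma+1)\Lambda^{-2}\le1/(4\Lambda).
\]

(c) Let $\mu=\|z\|$, and let $z'$ consist of the entries of $z$ of absolute value greater than $\mu\Lambda^{-2}$. By (i) there are at most $11$ of them, so~\eqref{eq:sketch} with $f=0$ gives $\|Az'\|\ge\mu/\Gamma$. Also $\|Az-Az'\|\le M\mu\Lambda^{-2}\le\mu/(2\Gamma)$. Therefore $\theta=2\Gamma\|Az\|$ satisfies $\mu\le\theta\le2M\Gamma\mu$. Rounding $z'/\theta$ gives a fitting candidate of the required form. For any fitting candidate $v$ of this form, $z'/\theta-v$ has at most $22<k$ nonzero entries. The calculation in (b), with $z'/\theta$ in place of $z^\circ$ and $f=0$, gives~\eqref{eq:acc}. Since $\mu/\theta\ge10/\Lambda$, we have $v_j\ne0$ whenever $|z_j|=\mu$.
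\end{proof}

\begin{theorem}\label{thm:loc}
There is a constant $C$ such that $m\ge2^{Ct^2}$ real numbers can be located among $2^t-1$ sorted real splitters in $O(m)$ expected time on a real-RAM with a floor function restricted to $O(\log m)$ bits.
\end{theorem}

\begin{proof}
We first analyse Algorithm~1 under the assumptions above, supposing that the operations of Lemma~\ref{lem:pack} never fail.

We show by induction that all residuals have absolute value at most $\sigma_\ell\Lambda^{-Z}$ after phase $\ell$. This is vacuous for $\ell=0$. Given the claim for $\ell-1$, Step~2.1 is correct by Lemma~\ref{lem:dec}(c), and it establishes~\eqref{eq:inv} for $\tau=0$. By Lemma~\ref{lem:dec}(b) every step is correct and~\eqref{eq:inv} is preserved. Moreover, every $j\in J$ has $\theta/(4\Lambda)<|z_j|\le\theta$ by~\eqref{eq:acc}. So $x_j$ is an unretired busy point of the bin, and $|x_j-y_{s_j}|$ belongs to phase $\ell$. A pair $(j,s)$ starts at most one move in each copy. By (ii) and (iv), the requests and the logs therefore meet the conditions of Lemma~\ref{lem:pack}.

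It remains to show that all clocks are at least $Z$ when Step~2.3 ends. Suppose that the smallest final clock in some block is $\tau_0<Z$. Let $n(\tau)$ be the number of bins of this block, in both copies, with final clock at most $\tau$. Take the first $\tau\ge\tau_0$ with $n(\tau+1)\le2n(\tau)$, and let $q=n(\tau+1)$. Since $2^{\tau-\tau_0}\le n(\tau)\le2R_\ell$, we have $\tau<2Z$. By the choice of $\tau$ we have $n(\tau-1)<n(\tau)/2$, so more than $q/4$ bins have final clock exactly $\tau$.

Each of these bins is asleep, and none of its points has been retired since its last attempt. By Lemma~\ref{lem:dec}(a) it has at least $k=440$ unretired points that are critical at $(\ell,\tau)$. By (i) they lie in at least $40$ groups. As a group is in two bins, more than $40q/8=5q$ groups contain such a point. All shifted distances of such a point exceed $\sigma_\ell\Lambda^{-\tau-2}$, so by~\eqref{eq:inv} both its bins have clock at most $\tau+1$. Thus more than $5q$ groups with a critical point have both bins in a set of $q$ bins. This contradicts (iii) and completes the induction.

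We now bound the cost. Steps~1 and~3 take $O(M)$ time. By~\eqref{eq:sum}, a block has at most $144D$ bins and makes at most $144D$ successful steps over all phases. Apart from the first one for each bin, a failed attempt can be charged to the retirement that woke the bin, and a retirement wakes at most two bins. So a block makes $O(D)$ attempts. In Step~2.1, every repetition for a group except the last retires a point. The last repetitions and the additions in Step~2.2 cost $O(LD/g)=O(D)$ per block. Step~2.4 takes time linear in the number of successful steps and slots, which is again $O(D)$ per block. Each attempt, repetition and retirement takes constant time, apart from the additive $O(D)$ in Lemma~\ref{lem:pack}(c), which is paid a constant number of times per round. A block without awake bins stays so for the rest of the phase, so a phase has $O(D)$ rounds. The additive terms thus sum to $O(LD^2)=O(M)$, and the batch takes $O(M)$ time.

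The run just analysed does not depend on the random choices made in the proof of Lemma~\ref{lem:pack}. By Lemmas~\ref{lem:sketch}--\ref{lem:good}, the actual run is therefore correct and ends within this time bound with probability $1-O(1/K)$. We abort a run that exceeds the bound or is about to make an illegal operation, such as a floor or a lookup out of range. Otherwise we check every reported leaf by two comparisons. If the run was aborted or a check fails, we locate the batch by binary search in $O(Mt)$ time. The expected cost per batch is $O(M+Mt/K)=O(M)$. Summing over the batches and adding the preprocessing gives $O(m)$.
\end{proof}

The algorithm never multiplies two quantities that depend on the real input, other than to undo a division by $\theta$. It forms linear combinations of points and splitters, divides them by a threshold, which is again such a combination, and computes with rational constants. All coefficients and constants have $2^{O(t)}$ bits. Limiting $t$ therefore limits the precision, and we include this in the main theorem.

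\begin{theorem}\label{thm:sort}
Any $N$ real numbers can be sorted in $O(N\sqrt{\log N})$ expected time on a real-RAM with a floor function restricted to $O(\log N)$ bits. More generally, for an integer $b\ge4$ they can be sorted in expected time
\[
O\big(N\sqrt{\log N}+(N\log N)/b\big)
\]
so that every number computed is an integer of $O(\log N)$ bits or a quotient of two affine forms in the input with integer coefficients of $2^{O(b)}$ bits.
\end{theorem}

\begin{proof}
To sort $m\le N$ numbers, let $t=\min\{b,\lfloor\sqrt{(\log_2m)/C}\rfloor\}$. If $t<4$, then $m$ is bounded and we sort directly. Otherwise we draw $K-1=2^t-1$ splitters from the numbers, independently and uniformly, and sort them by comparisons. We locate all numbers by Theorem~\ref{thm:loc}, set aside those equal to a splitter, and recurse on the open intervals between splitters, including the two unbounded ones. Without the recursion this takes $O(m)$ expected time.

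Fix a number $x$. It is passed to the same recursive call as a number $x'$ only if no number from $x$ to $x'$ in sorted order was drawn. The expected size of the call containing $x$ is thus at most $2\sum_{i=1}^m(1-i/m)^{K-1}\le2m/K$. With probability at least $1/2$, the logarithm of the size therefore drops by at least $t-2\ge t/2$. There can be $O((\log N)/b)$ such drops with $t=b$. Every other such drop decreases $\sqrt{\log m}$ by $\Omega(1)$. So $x$ takes part in $O(\sqrt{\log N}+(\log N)/b)$ calls in expectation, and summing over $x$ gives the general bound. The first statement is the case $b=\Theta(\sqrt{\log N})$.
\end{proof}

Taking $b$ to be a small constant times $\log\log N$ gives the bound $O(N\log N/\log\log N)$ with coefficients of $O(\log N)$ bits.

We now return to the plane. Van der Hoog et al.~\cite{hrsw26} consider $N$ points given in sorted order along each axis, together with the permutation between the two orders. They construct a compressed quadtree of the points in $O(N\sqrt{\log N})$ expected time on the real-RAM. By the linear-time reductions of~\cite{bm11,lm12} they obtain the same bound for the structures below. Two applications of Theorem~\ref{thm:sort} provide their input.

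\begin{corollary}\label{cor:dt}
For $N$ points in general position in the plane, with arbitrary real coordinates and arbitrary spread, the Delaunay triangulation, the Voronoi diagram, the nearest-neighbor graph and the Euclidean minimum spanning tree can be constructed in $O(N\sqrt{\log N})$ expected time on a real-RAM with a floor function restricted to $O(\log N)$ bits.
\end{corollary}

The same bound holds for every problem that takes linear time after sorting, such as element distinctness and planar convex hulls. We have made no attempt to keep the constants small. Whether arbitrary reals can be sorted in linear time with the restricted floor function remains open.

\end{document}
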